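\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\Csol}{C_{\rm sol}}
\newcommand{\hK}{\widehat{K}}
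\newcommand{\tL}{\widetilde{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The spectral element method resolves elastic waves with any number of points per wavelength above $\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the spectral element method, with Gauss--Lobatto quadrature in every term, for acoustic and anisotropic elastic waves in a piecewise-smooth body with curved boundaries and interfaces. A classical rule says that this method needs $\pi$ points per wavelength. The rule has been justified by dispersion analysis for constant coefficients on uniform grids.

We prove the rule for heterogeneous media and curved meshes, with the wavelength being that of the slowest bulk or surface wave. Suppose that the number of points per wavelength at frequency $k$ is any fixed number above $\pi$, the elements are small, and the degree is at least $C\log k$. Then (i) the time-harmonic problem is solved without pollution whenever its solution operator is polynomially bounded, which is the case for most $k$, (ii) every eigenfrequency up to $k$ is computed to within any prescribed power of $1/k$, with no spurious modes, and (iii) waves with frequencies up to $k$ are propagated with this accuracy for polynomially long times. Below $\pi$ points per wavelength, some of these waves cannot be approximated in the discrete space.

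The main new tool is a map that turns Gauss--Lobatto quadrature into exact integration on another conforming space, up to an error that vanishes as the degree grows and the elements shrink.

\paragraph{Keywords:} spectral element method, elastic waves, high frequency, pollution effect, mass lumping, Rayleigh waves.

\paragraph{AMS subject classifications:} 65N35, 65N25, 65M70, 74J05, 74J15
\end{abstract}

\section{Introduction and statement of the main results}

\subsection{The wave problems and the $k$-dependence of the solution operator}

The question addressed here is how many unknowns per wavelength the spectral element method needs when a heterogeneous body is many wavelengths across.

\begin{definition}[The medium]\label{def:medium}
Let $\Omega\subset\R^d$, $d\geq2$, be a bounded domain with $C^\infty$ boundary $\Gamma_D\sqcup\Gamma_N$, where $\Gamma_D$ is a union of components of $\partial\Omega$. Let $\Gamma_I\subset\Omega$ be a closed $C^\infty$ hypersurface, possibly empty or disconnected, and let $\Gamma:=\partial\Omega\cup\Gamma_I$. A function is \emph{piecewise smooth} if it is $C^\infty$ off $\Gamma$ and up to $\Gamma$ from each side. For $\nu\geq1$ let $\cH:=\{u\in H^1(\Omega;\C^\nu):u|_{\Gamma_D}=0\}$ and
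\[
a(u,v):=\int_\Omega A\nabla u:\overline{\nabla v},\qquad m(u,v):=\int_\Omega\rho\,u\cdot\overline v .
\]
Here $A(x)$ is Hermitian and nonnegative on $\C^{\nu\times d}$, $\inf\rho>0$, and $A$ and $\rho$ are piecewise smooth. We assume that, for some $c>0$,
\begin{equation}\label{eq:Korn}
a(u,u)+m(u,u)\geq c\|u\|^2_{H^1(\Omega)}\quad\text{for all }u\in\cH .
\end{equation}
\end{definition}

Acoustics is the case $\nu=1$. Linear elasticity, isotropic or not, is the case $\nu=d$. There \eqref{eq:Korn} is Korn's inequality, $\Gamma_N$ is the free surface, and $\Gamma_I$ consists of welded contacts.

We write $\|\cdot\|$ for $L^2$ norms, $\|u\|_m^2:=m(u,u)$, and $\|u\|_k^2:=\|\nabla u\|^2+k^2\|u\|^2$. The eigenfrequencies $0\leq\omega_1\leq\omega_2\leq\dots$ and the $m$-orthonormal modes $\phi_j$ are defined by $a(\phi_j,v)=\omega_j^2m(\phi_j,v)$ for all $v\in\cH$. Let
\[
\cM_k:=\operatorname{span}\{\phi_j:\omega_j\leq k\}.
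\]
By the min--max principle, $\dim\cM_k$ is comparable to $k^d$ for large $k$.

\begin{definition}[The time-harmonic problem]
Let $A_1$ and $Z$ be Hermitian and $\rho_1$ real, all piecewise smooth and independent of $k$. Let
\[
b(u,v):=a(u,v)-k^2m(u,v)-\ri\,\ell(u,v),
\]
\[
\ell(u,v):=\int_\Omega\big(A_1\nabla u:\overline{\nabla v}+k^2\rho_1u\cdot\overline v\big)+k\int_{\Gamma_N}Zu\cdot\overline v .
\]
Given a bounded antilinear functional $f$ on $\cH$, find $u\in\cH$ such that
\begin{equation}\label{eq:harm}
b(u,v)=\langle f,v\rangle\quad\text{for all }v\in\cH .
\end{equation}
Let $\Csol(k)\in(0,\infty]$ be the least constant such that $\|u\|_k\leq\Csol(k)\sup_{\|v\|_k=1}|b(u,v)|$ for all $u\in\cH$.
\end{definition}

The form $\ell$ models attenuation and absorbing boundary conditions, and may vanish. If $\Csol(k)<\infty$ then, by the Fredholm alternative, \eqref{eq:harm} and its adjoint are well posed with the same bound. The next lemma is an elementary analogue, for bounded bodies, of the result of \cite{LSW1} for scattering problems.

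\begin{lemma}[Polynomial boundedness at most frequencies]\label{lem:most}
If $A_1,\rho_1,Z\geq0$, then there exists $C>0$ such that, for every $k_0\geq1$, $\Csol(k)\leq Ck^{2d+4}$ for all $k\geq k_0$ outside a set of measure at most $C/k_0$.
\end{lemma}

\subsection{The spectral element method}\label{sec:SEM}

\paragraph{The mesh.}
We fix a partition of $\overline\Omega$ into finitely many curved blocks $B=F_B([0,1]^d)$, where each $F_B$ is a $C^\infty$ diffeomorphism up to the boundary. We assume that
\begin{itemize}
\item two distinct blocks $B,B'$ either are disjoint or meet in a common face (of any dimension), on whose preimage $F_{B'}^{-1}\circ F_B$ is an isometry, and
\item each $B\cap\Gamma$ is a union, possibly empty, of $(d-1)$-dimensional faces of $B$.
\end{itemize}
The cubed-sphere partition of a layered ball is an example. Given $h$ with $1/h\in\mathbb N$, we cut each $[0,1]^d$ into cubes of side $h$. Their images are the elements $K$, with element maps $F_K(t):=F_B(y_K+ht/2)$ on $\hK:=[-1,1]^d$. Let $\QQ_p$ be the polynomials of degree at most $p$ in each variable (written $\PP_p$ in one variable), and let
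\[
V^p:=\{v\in\cH: v\circ F_K\in(\QQ_p)^\nu\text{ for all }K\}.
\]
Let $I_p$ denote elementwise interpolation at the tensor-product Gauss--Lobatto--Legendre (GLL) nodes. It maps continuous members of $\cH$ into $V^p$.

\paragraph{The discrete problems.}
The forms $a_h,m_h,b_h$ are obtained from $a,m,b$ by pulling each integral back to $\hK$, or to a face of $\hK$, and applying the GLL rule with $p+1$ nodes in each direction. The mass matrix is then diagonal. This is the method of \cite{Pa} in the form used in computational seismology \cite{KV}. Let $\omega_{1,h}\leq\omega_{2,h}\leq\dots$ be the eigenfrequencies of $(a_h,m_h)$ on $V^p$, with $\omega_{j,h}:=\infty$ for $j>\dim V^p$.

\subsection{The number of points per wavelength}

A wavelength in an anisotropic body depends on position, direction and polarisation, and waves guided by $\Gamma$ can be shorter than any bulk wave. The following definition accounts for all of this.

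Given $x\in\overline\Omega$, freeze the geometry and the coefficients at $x$. That is, let $\Omega_x$ be the tangent half-space if $x\in\partial\Omega$, and $\R^d$ otherwise. Let $\cH_x$ be $H^1_0(\Omega_x;\C^\nu)$ if $x\in\Gamma_D$, and $H^1(\Omega_x;\C^\nu)$ otherwise. Define $a_x$ and $m_x$ on $\cH_x$ with the constant coefficients $A(x)$ and $\rho(x)$; if $x\in\Gamma_I$, use the two one-sided values on the two sides of the tangent plane. The frozen problem is invariant under translations in $\mathsf T_x$, which is the tangent plane if $x\in\Gamma$ and $\R^d$ otherwise. Applying \eqref{eq:Korn} to functions concentrating at $x$ gives
\begin{equation}\label{eq:Kornx}
a_x(w,w)\geq c\|\nabla w\|^2\quad\text{for all }w\in\cH_x,\ x\in\overline\Omega .
\end{equation}

\begin{definition}[Slowness and points per wavelength]\label{def:G}
For $e\in\mathsf T_x$, define $s(x,e)\geq0$ by
\begin{equation}\label{eq:s}
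s(x,e)^2:=\sup_{0\neq w\in\cH_x}\frac{m_x(\partial_ew,\partial_ew)}{a_x(w,w)} .
\end{equation}
Let $S$ be the supremum of $s(F_B(y),\partial_iF_B(y))$ over all blocks $B$, all $1\leq i\leq d$, and all $y\in[0,1]^d$ with $\partial_iF_B(y)\in\mathsf T_{F_B(y)}$. The \emph{number of points per wavelength} at frequency $k$ is
\[
G:=\frac{2\pi p}{khS}.
\]
\end{definition}

By \eqref{eq:Kornx}, $0<S<\infty$. By Fourier transformation along $\mathsf T_x$, $s(x,e)$ is the largest value of $\xi\cdot e$ among the wave vectors $\xi$ of waves of unit frequency in the frozen medium. Thus $2\pi/(kS)$ is the shortest wavelength seen along any mesh line, measured in block coordinates, in which there are $p/h$ nodes per unit length.

For example, in isotropic elasticity $s(x,e)=|e|/c_S(x)$ off $\Gamma$ and $s(x,e)=|e|/c_R(x)$ on $\Gamma_N$, where $c_S$ and $c_R$ are the shear and Rayleigh speeds. On $\Gamma_I$, \eqref{eq:s} also detects Stoneley waves when they exist.

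\subsection{The main result: $\pi$ points per wavelength is the threshold}

\paragraph{Existing results on the resolution needed by high-order methods.}
\begin{itemize}
\item The number $\pi$ goes back to Gottlieb and Orszag \cite{GO}, who studied polynomial expansions of a sinusoid on an interval. The corresponding statement for one-dimensional spectra is in \cite{WT}; see \cite{Zh} for the general question of how many computed eigenvalues are reliable.
\item The results closest to ours are the dispersion analyses of Ainsworth \cite{Ai} (exact integration) and Ainsworth and Wajid \cite{AW} (GLL quadrature). They locate the onset of accuracy at $\pi$ points per wavelength for the scalar equation with constant coefficients on a uniform grid. Dispersion for elastic waves and for distorted grids is studied in \cite{DS,OS}. These analyses concern plane waves on periodic grids, and do not give error bounds for boundary value problems.
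\item For the Helmholtz equation, frequency-uniform quasioptimality of the $hp$-FEM was proved by Melenk and Sauter \cite{MS1,MS2}, and extended to variable coefficients in \cite{LSW3,GLSW1,GLSW2,BCM}. The recent paper \cite{GMS} weakens analyticity at boundaries and interfaces to Gevrey regularity. These results assume exact integration and a \emph{sufficiently large} number of points per wavelength. The same holds for the elasticity problem on a circular domain in \cite{Be}.
\item For fixed $p$, frequency-explicit bounds are known for general wave problems \cite{CN} and in the presence of geometric error \cite{CS}. They require the number of points per wavelength to grow with $k$. Error bounds including GLL quadrature, such as \cite{LAZ}, concern the limit of mesh refinement for a fixed solution.
\end{itemize}
To our knowledge, it has not been proved for heterogeneous media on curved meshes that the method of \S\ref{sec:SEM} stays accurate as $k\to\infty$ with any bounded number of points per wavelength.

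\paragraph{Statement of the main result.}

\begin{theorem}[More than $\pi$ points per wavelength suffice]\label{thm:main}
Given $\pi<G_0<G_1$, $0<\theta<1$ and $M,N>0$, there exist $k_0,h_0,C_1,C>0$ such that the following hold whenever
\begin{equation}\label{eq:res}
k\geq k_0,\qquad h\leq h_0,\qquad p\geq C_1\log k,\qquad G_0\leq G\leq G_1 .
\end{equation}

(i) \emph{(No pollution.)} Suppose that $\Csol(k)\leq k^M$, and let $u$ solve \eqref{eq:harm}. There is a unique $u_h\in V^p$ with $b_h(u_h,v)=\langle f,v\rangle$ for all $v\in V^p$, and
\begin{equation}\label{eq:qo}
\|u-u_h\|_k\leq C\min_{w\in V^{\lfloor\theta p\rfloor}}\|u-w\|_k+k^{-N}\|u\|_k .
\end{equation}
If $f=m(g,\cdot)$ with $g\in\cM_k$, then $\|u-u_h\|_k\leq k^{-N}\|g\|$.

(ii) \emph{(No missing or spurious modes.)} For every $j$ with $\min\{\omega_j,\omega_{j,h}\}\leq k$,
\[
|\omega_{j,h}^2-\omega_j^2|\leq k^{-N}.
\]

(iii) \emph{(Long times.)} Let $u_0,u_1\in\cM_k$. Let $u(t)$ solve $m(\ddot u,v)+a(u,v)=0$ for all $v\in\cH$, with $(u,\dot u)(0)=(u_0,u_1)$. Let $u_h(t)\in V^p$ solve $m_h(\ddot u_h,v)+a_h(u_h,v)=0$ for all $v\in V^p$, with $(u_h,\dot u_h)(0)=(I_pu_0,I_pu_1)$. Then
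\[
\|u(t)-u_h(t)\|_k\leq k^{-N}\big(\|u_0\|+\|u_1\|\big)\quad\text{for }|t|\leq k^N .
\]
\end{theorem}

\begin{theorem}[Fewer than $\pi$ points per wavelength do not suffice]\label{thm:sharp}
Let $0<G_*<\pi$. Along any sequence $(k,h,p)$ with $h\to0$, $p\to\infty$ and $G\leq G_*$,
\[
\liminf\ \max_{0\neq u\in\cM_k}\ \min_{v\in V^p}\frac{\|u-v\|_m}{\|u\|_m}\geq\sqrt{1-(G_*/\pi)^2}.
\]
\end{theorem}

We add four comments.
\begin{itemize}
\item Under \eqref{eq:res}, $\dim V^p$ is comparable to $k^d$. Part (ii) therefore shows that a fixed proportion of the discrete spectrum is accurate. Parts (ii) and (iii) need no bound on $\Csol$.
\item By Theorem \ref{thm:sharp}, Part (iii) fails below the threshold, whatever discrete initial data are used. Surface waves cannot be left out of the count: on a free surface the relevant wavelength is the Rayleigh wavelength.
\item Theorem \ref{thm:main} also holds for isoparametric elements, i.e., with the Jacobians at the nodes computed from the interpolant of $F_K$; see Remark \ref{rem:iso}.
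\item The results are asymptotic, and $k_0,h_0,C_1$ are not explicit. We do not treat corners, fluid--solid interfaces or time stepping. Our data need only be $C^\infty$, whereas \cite{GMS} requires Gevrey regularity at $\Gamma$. On the other hand, \cite{GMS} allows general simplicial meshes and any constant in front of $\log k$.
\end{itemize}

\subsection{The ideas behind Theorem \ref{thm:main}}\label{sec:ideas}

Let
\[
\kappa:=(G_0/\pi)^{1/6}>1,\qquad q:=\lfloor\theta p\rfloor .
\]
Increasing $\theta$ strengthens \eqref{eq:qo}, and so we assume that $\theta\geq1/\kappa$. We call a quantity \emph{negligible} if, for every $N$, it is at most $k^{-N}$ under \eqref{eq:res} once $h_0$ is small enough and $k_0,C_1$ are large enough, uniformly in any other parameters. The symbol $\cN$ denotes such a quantity. Multiplying it by a fixed power of $k$ gives another.

\paragraph{Ingredient 1: a frequency splitting by the functional calculus.}
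Let $\Pi$ be the $m$-orthogonal projection onto $\cM_{\kappa k}$. The form $\Re b$ is coercive on $\ker\Pi$, and the range of $\Pi$ is handled by the duality argument of Schatz \cite{Sc}. Frequency cut-offs defined by a self-adjoint operator, with a polynomial bound used to discard small remainders, come from \cite{GLSW1,GLSW2}. Their use in a G\aa rding inequality is as in \cite{GS}.

\paragraph{Ingredient 2: GLL quadrature is asymptotically exact integration on another space.}
The GLL rule overestimates the squared norm of the top Legendre mode by the factor $2+1/p$. The usual norm equivalence therefore loses a constant, which destroys the threshold. For elasticity it does not by itself give Korn's inequality on curved elements. We use the following result instead.

\begin{theorem}[Unfolding the quadrature]\label{thm:unfold}
There exist $p_0,C>0$ such that, for all $h$ and all $p\geq p_0$, there is a linear map $\cE:V^p\to\cH$ with the following properties for all $v\in V^p$.

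(a) $C^{-1}\|v\|\leq\|\cE v\|\leq C\|v\|$ and $C^{-1}\|\nabla v\|\leq\|\nabla\cE v\|\leq C\|\nabla v\|$.

(b) With $\epsilon:=h+1/\log p$,
\[
|a_h(v,v)-a(\cE v,\cE v)|\leq C\epsilon\|\nabla v\|^2,\qquad|m_h(v,v)-m(\cE v,\cE v)|\leq C\epsilon\|v\|^2 .
\]

(c) For every $K$, $(\cE v-v)\circ F_K$ is orthogonal in $L^2(\hK)$ to $(\QQ_n)^\nu$ for $n<p-\sqrt p$.
\end{theorem}

The map $\cE$ reflects the highest Legendre coefficients about a central index. The top mode is fixed by this reflection, and so the doubled weight that the GLL rule gives it is exactly the one that makes the reflection an isometry.

\paragraph{Ingredient 3: polynomial approximation up to the threshold.}

\begin{theorem}[Approximation of low-frequency waves]\label{thm:approx}
Let $\omega_j\leq\kappa k$. Then $\|\phi_j-I_q\phi_j\|_{W^{1,\infty}(\Omega)}$ is negligible. Suppose in addition that $\Csol(k)\leq k^M$, and that $z\in\cH$ solves either $b(z,\cdot)=m(\phi_j,\cdot)$ or $b(\cdot,z)=m(\cdot,\phi_j)$. Then $\|z-I_qz\|_{W^{1,\infty}(\Omega)}$ is negligible.
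\end{theorem}

Away from $\Gamma$, and along $\Gamma$, \eqref{eq:s} confines the Fourier transform of a solution in each mesh direction. Normal to $\Gamma$ this fails, because of evanescent waves. There we substitute $t=\cos\vartheta$ in the equation, and obtain an operator on the circle that is elliptic at Chebyshev indices beyond the threshold, for propagating and evanescent waves alike. In both cases we conclude using exponential weights of Combes--Thomas type \cite{CT}. Capping the weights at $k^N$ makes $C^\infty$ data sufficient.

\subsection{Outline of the rest of the paper}

Section \ref{sec:main} deduces Theorem \ref{thm:main} from Theorems \ref{thm:unfold} and \ref{thm:approx}, which are proved in Sections \ref{sec:unfold} and \ref{sec:approx}. Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}. Appendix \ref{app:poly} lists the standard facts (P1)--(P5) about polynomials that we use, and Appendix \ref{app:most} proves Lemma \ref{lem:most}. Constants $c,C$ are independent of $k,h,p$ and $N$. Further dependence is shown by subscripts.

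\section{Proof of Theorem \ref{thm:main} using Theorems \ref{thm:unfold} and \ref{thm:approx}}\label{sec:main}

\subsection{The discrete forms are consistent and satisfy a G\aa rding inequality}

Under \eqref{eq:res}, $p/h$ is comparable to $k$, and so $p,h^{-1}\leq Ck$. By (P1) and (P2), on $V^p$ the norms $\|\cdot\|$ and $m_h(\cdot,\cdot)^{1/2}$ are equivalent, and $\|v\|_k\leq Ck^2\|v\|$. Let $R:=\dim\cM_{\kappa k}\leq Ck^d$.

\begin{lemma}[Consistency]\label{lem:cons}
If $u,v\in V^p$ and at least one of them lies in $V^q$, then
\[
|(a-a_h)(u,v)|+|(m-m_h)(u,v)|+|(b-b_h)(u,v)|\leq\cN\|u\|\|v\| .
\]
\end{lemma}

\begin{proof}
On $\hK$, or on one of its faces, each integrand is a polynomial of degree at most $p+q$ in each variable times a coefficient. Up to a scaling factor, this coefficient is a fixed smooth function of $y_K+ht/2$. By (P3), for every $l$ that function is within $C_l(h/p)^l\leq C_lk^{-l}$ of a member of $\QQ_{p-q-1}$. After this replacement the rule is exact. The replacement changes the exact and the discrete integrals negligibly, by (P1), (P2) and the trace inequality.
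\end{proof}

\begin{lemma}[Discrete G\aa rding inequality]\label{lem:Garding}
If $h_0$ is small enough and $k_0,C_1$ are large enough, then
\[
a_h(v,v)-\kappa k^2m_h(v,v)\geq c\|v\|_k^2-Ck^2\|\Pi v\|^2\quad\text{for all }v\in V^p .
\]
\end{lemma}

\begin{proof}
If $\omega_j>\kappa k$ then $\omega_j^2-\kappa k^2\geq c(\omega_j^2+k^2)$. Expanding in modes and using \eqref{eq:Korn}, we find that
\[
a(w,w)-\kappa k^2m(w,w)\geq c\|w\|_k^2-Ck^2\|\Pi w\|^2\quad\text{for all }w\in\cH .
\]
Take $w=\cE v$. Since $h+1/\log p$ is small, Parts (a) and (b) of Theorem \ref{thm:unfold} give the claim with $\Pi\cE v$ in place of $\Pi v$.

It remains to show that $|m(\cE v-v,\phi_j)|\leq\cN\|v\|$ for $j\leq R$. By Theorem \ref{thm:approx} we may replace $\phi_j$ by $I_q\phi_j$. By (P3) we may also replace the weight $(\rho\circ F_K)|\det DF_K|$ on each element by a member of $\QQ_n$, with $n:=\lfloor(1-\theta)p/2\rfloor$. Since $q+n<p-\sqrt p$ for large $p$, the resulting integrals vanish by Part (c) of Theorem \ref{thm:unfold}.
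\end{proof}

\begin{remark}[Isoparametric elements]\label{rem:iso}
Replacing $F_K$ by its GLL interpolant does not move the nodes. By (P2) and (P3), it changes $h^{-1}DF_K$ negligibly. The discrete forms therefore change by at most $\cN\|u\|\|v\|$, while $a_h$ stays nonnegative and $a_h,m_h$ and the discrete version of $\ell$ stay Hermitian. Lemmas \ref{lem:cons} and \ref{lem:Garding}, and hence the rest of this section, are unaffected.
\end{remark}

\subsection{Proof of Part (i)}

Suppose that $u_h$ is a discrete solution. Let $w\in V^q$ and $e:=u_h-w$. By Lemma \ref{lem:cons},
\begin{equation}\label{eq:Strang}
|b_h(e,v)-b(u-w,v)|\leq\cN\|w\|\|v\|\quad\text{for all }v\in V^p .
\end{equation}
For $j\leq R$, let $z_j$ solve $b(\cdot,z_j)=m(\cdot,\phi_j)$, so that $\|z_j\|_k\leq Ck^M$. Write $\approx$ for equality up to $\cN(\|e\|_k+\|w\|_k+\|u\|_k)$. Using Theorem \ref{thm:approx}, Lemma \ref{lem:cons}, \eqref{eq:Strang}, and Theorem \ref{thm:approx} again, we obtain
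\[
m(e,\phi_j)=b(e,z_j)\approx b(e,I_qz_j)\approx b_h(e,I_qz_j)\approx b(u-w,I_qz_j)\approx b(u-w,z_j)=m(u-w,\phi_j).
\]
Since $R\leq Ck^d$ and $\|w\|_k\leq\|u\|_k+\|u-w\|_k$, it follows that
\[
k\|\Pi e\|\leq C\|u-w\|_k+\cN\big(\|e\|_k+\|u\|_k\big).
\]
Now $\Re b_h(e,e)=a_h(e,e)-k^2m_h(e,e)$. Thus Lemma \ref{lem:Garding} and \eqref{eq:Strang} with $v=e$ give
\[
c\|e\|_k^2\leq\big(C\|u-w\|_k+\cN\|u\|_k\big)\|e\|_k+Ck^2\|\Pi e\|^2 .
\]
Hence $\|e\|_k\leq C\|u-w\|_k+\cN\|u\|_k$, which proves \eqref{eq:qo}. The case $f=0$, $w=0$ gives uniqueness of $u_h$, and therefore existence.

If $f=m(g,\cdot)$ with $g\in\cM_k$, then $\|u\|_k\leq Ck^M\|g\|$. Expanding $g$ in modes and applying Theorem \ref{thm:approx} gives $\|u-I_qu\|_k\leq\cN\|g\|$. The last assertion follows from \eqref{eq:qo} with a larger $N$. \qed

\subsection{Proof of Parts (ii) and (iii)}

Equip $V^p$ with the inner product $m_h$, and let $P_h\geq0$ be the operator defined by $m_h(P_hu,v)=a_h(u,v)$. Its norm is at most $Ck^4$. For $j\leq R$ and $v\in V^p$, Theorem \ref{thm:approx} and Lemma \ref{lem:cons} give
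\begin{equation}\label{eq:quasi1}
|m_h(I_q\phi_j,v)-m(\phi_j,v)|+|a_h(I_q\phi_j,v)-\omega_j^2m(\phi_j,v)|\leq\cN\|v\| .
\end{equation}
Therefore, for $i,j\leq R$,
\begin{equation}\label{eq:quasi2}
|m_h(I_q\phi_i,I_q\phi_j)-\delta_{ij}|\leq\cN,\qquad\|(P_h-\omega_j^2)I_q\phi_j\|\leq\cN .
\end{equation}

Let $\Phi:=I_q\cM_{\kappa k}$. Applying the inverse square root of the Gram matrix to the $I_q\phi_j$ changes them negligibly, and gives an orthonormal basis of $\Phi$ that still satisfies \eqref{eq:quasi2}. If $v\in\Phi^\perp$, then $\|\Pi v\|\leq\cN\|v\|$ by \eqref{eq:quasi1}, and so $a_h(v,v)\geq\kappa k^2m_h(v,v)$ by Lemma \ref{lem:Garding}. Thus, on $\Phi\oplus\Phi^\perp$, the operator $P_h$ differs negligibly in norm from
\[
\operatorname{diag}(\omega_1^2,\dots,\omega_R^2)\oplus P',\qquad\text{where }P'\geq\kappa k^2 .
\]
The eigenvalues of this operator below $\kappa k^2$ are exactly the $\omega_j^2$ below $\kappa k^2$. By the min--max principle,
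\[
\big|\min\{\omega_{j,h}^2,\kappa k^2\}-\min\{\omega_j^2,\kappa k^2\}\big|\leq\cN\quad\text{for all }j,
\]
and Part (ii) follows since $\kappa>1$.

For Part (iii), assume that $\|u_0\|+\|u_1\|=1$. Then $u(t)\in\cM_k$ and $\|u(t)\|\leq C(1+|t|)$. Let $e:=u_h-I_qu$. Its initial data are negligible by (P2) and Theorem \ref{thm:approx}, because $I_p\phi_j-I_q\phi_j=I_p(\phi_j-I_q\phi_j)$. By \eqref{eq:quasi2}, $\|\ddot e+P_he\|\leq\cN(1+|t|)$. Since $P_h\geq0$, Duhamel's formula gives $\|e(t)\|\leq\cN(1+|t|)^3$. The inverse inequality and Theorem \ref{thm:approx} then give $\|u(t)-u_h(t)\|_k\leq\cN(1+|t|)^3$, and the result follows. \qed

\section{Proof of Theorem \ref{thm:unfold}}\label{sec:unfold}

\subsection{The construction in one dimension}

Let $L_n$ be the Legendre polynomials, and let $(\cdot,\cdot)_p$ be the GLL inner product on $\PP_p$.

\begin{lemma}\label{lem:1d}
Let $p\geq16$ and $J:=\lfloor\sqrt p\rfloor$. There exist linear maps $E,T:\PP_p\to\PP_{p+3J}$ such that the following hold for all $u,v\in\PP_p$.

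(i) $E$ commutes with the reflection $t\mapsto-t$, and $Eu-u$ vanishes at $\pm1$ and is orthogonal to $\PP_{p-J-1}$.

(ii) $(Tu,Tv)_{L^2(-1,1)}=(u,v)_p$.

(iii) $\displaystyle\|Eu-Tu\|\leq\frac C{\log p}\|u\|$ and $\displaystyle\|(Eu)'-T(u')\|\leq\frac C{\log p}\|u'\|$.
\end{lemma}

\begin{proof}
\emph{Step 1: the isometry.} For $j\geq0$ let
\[
\tau_j:=\frac\pi2\min\Big\{1,\frac{\log(1+j)}{\log J}\Big\},\qquad\alpha_j:=\sin\tau_j,\qquad\beta_j:=\cos\tau_j .
\]
Then $(\alpha_j,\beta_j)=(1,0)$ for $j\geq J-1$, and
\begin{equation}\label{eq:slow}
|\alpha_j-\alpha_{j-1}|+|\beta_j-\beta_{j-1}|\leq\frac C{j\log p}\quad\text{for }j\geq1 .
\end{equation}
Let $p':=p+2J$ and
\[
\tL_j:=2^{-1/2}\big(L_{p'-j}+(-1)^jL_{p'+j}\big),\qquad0\leq j\leq J .
\]
These polynomials are orthogonal to each other and to $\PP_p$. By (P1), both $\|\tL_j\|^2$ and $(L_{p-j},L_{p-j})_p$ equal $p^{-1}(1+O(J/p))$ if $1\leq j\leq J$. Since $\tL_0=\sqrt2L_{p'}$, both equal $2p^{-1}(1+O(J/p))$ if $j=0$. Define
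\[
T_0L_{p-j}:=\alpha_jL_{p-j}+\beta_j\tL_j\quad(j\leq J-2),\qquad T_0L_{p-j}:=L_{p-j}\quad(j\geq J-1).
\]
As $\alpha_0=0$, the map $T_0$ sends the $(\cdot,\cdot)_p$-orthogonal basis $\{L_n\}$ to an $L^2$-orthogonal family, changing norms by factors $1+O(J/p)$. Normalising these images gives a map $T$ that satisfies (ii), with $\|T-T_0\|\leq CJ/p$. It suffices to prove (iii) for $T_0$.

\emph{Step 2: the map $E$.} Write $u=\sum_{j=0}^pu_jL_{p-j}$, and let $c_j:=u_j+u_{j-2}+\cdots$, the sum being over nonnegative indices. Define
\begin{equation}\label{eq:E}
Eu:=u+\sum_{j=0}^{J-2}c_j\Big[(\alpha_j-1)(L_{p-j}-L_{p-j-2})+\beta_j(\tL_j-\tL_{j+2})\Big].
\end{equation}
The $j$th bracket vanishes at $\pm1$ and contains only modes of degree at least $p-J$. It has the parity of $p-j$, as do the modes that contribute to $c_j$. This proves (i).

Since $c_j=u_j+c_{j-2}$ for $j\geq2$, collecting coefficients in \eqref{eq:E} gives
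\[
Eu-T_0u=\sum_{j=2}^Jc_{j-2}\Big[(\alpha_j-\alpha_{j-2})L_{p-j}+(\beta_j-\beta_{j-2})\tL_j\Big].
\]
By orthogonality, \eqref{eq:slow} and the discrete Hardy inequality,
\[
\|Eu-T_0u\|^2\leq\frac C{p\log^2p}\sum_{j=0}^{J-2}\Big(\frac1{j+1}\sum_{l\leq j}|u_l|\Big)^2\leq\frac C{p\log^2p}\sum_{j=0}^{J-2}|u_j|^2\leq\frac C{\log^2p}\|u\|^2 .
\]

\emph{Step 3: the derivative.} The identity $(L_n-L_{n-2})'=(2n-1)L_{n-1}$ gives
\[
u'=\sum_{j=0}^{p-1}g_jL_{p-j-1},\qquad g_j:=(2p-2j-1)c_j .
\]
For $j\leq J-2$ it also gives
\begin{align*}
(\tL_j-\tL_{j+2})'&=2^{-1/2}\Big[(2p'-2j-1)L_{p'-j-1}+(-1)^{j+1}(2p'+2j+3)L_{p'+j+1}\Big]\\
&=(2p-2j-1)(\tL_{j+1}+r_j),
\end{align*}
where $r_j$ is a combination of $L_{p'-j-1}$ and $L_{p'+j+1}$ with coefficients $O(J/p)$. Hence
\[
(Eu)'-T_0(u')=\sum_{j=0}^{J-2}g_j\Big[(\alpha_j-\alpha_{j+1})L_{p-j-1}+(\beta_j-\beta_{j+1})\tL_{j+1}+\beta_jr_j\Big].
\]
The brackets are mutually orthogonal, and the $j$th has norm at most $C\|L_{p-j-1}\|/\log p$. This proves the second bound in (iii).
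\end{proof}

\subsection{The construction on the mesh}

Define $\cE$ componentwise by $(\cE v)\circ F_K:=E^{\otimes d}(v\circ F_K)$. By Part (i) of Lemma \ref{lem:1d}, the trace of $E^{\otimes d}u$ on a face of $\hK$ is $E^{\otimes(d-1)}$ applied to the trace of $u$. Moreover, $E^{\otimes(d-1)}$ commutes with the isometries of that face. Thus $\cE v$ is continuous and vanishes on $\Gamma_D$, i.e., $\cE v\in\cH$. If $\pi_n$ is the $L^2$ projection onto $\PP_n$ and $n<p-J$, then $\pi_nE=\pi_n$. Taking tensor products proves (c).

Since $E1=1$, we can write $(Eu)'=E_1(u')$ with $E_1$ linear on $\PP_{p-1}$. By Part (iii) of Lemma \ref{lem:1d}, both $E$ and $E_1$ are within $C/\log p$ of $T$ in operator norm. Replacing one tensor factor at a time, we obtain
\begin{equation}\label{eq:tensor}
\|\partial^\gamma E^{\otimes d}u-T^{\otimes d}\partial^\gamma u\|\leq\frac C{\log p}\|\partial^\gamma u\|\quad\text{for }u\in\QQ_p,\ |\gamma|\leq1 .
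\end{equation}
The map $T^{\otimes d}$ is an isometry from the tensor-product GLL inner product to $L^2(\hK)$. Together with (P1), this proves (a) for large $p$. It also shows that, for $u,v\in\QQ_p$ and $|\gamma|,|\gamma'|\leq1$,
\[
\big|(\partial^\gamma u,\partial^{\gamma'}v)_p-(\partial^\gamma E^{\otimes d}u,\partial^{\gamma'}E^{\otimes d}v)_{L^2(\hK)}\big|\leq\frac C{\log p}\|\partial^\gamma u\|\|\partial^{\gamma'}v\| .
\]
This gives (b) when the coefficients, in block coordinates, are constant on each element. In general they oscillate by $O(h)$ on each element, which contributes the term $Ch$ in (b). \qed

\section{Proof of Theorem \ref{thm:approx}}\label{sec:approx}

In this section $O(k^{-\infty})$ means $O(k^{-N})$ for every $N$, with a constant that may depend on $N$. Let $\sigma:=khS/2=\pi p/G$. By \eqref{eq:res} and the choices of $\kappa$ and $\theta$,
\begin{equation}\label{eq:sigma}
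\sigma\geq c\,C_1\log k,\qquad\kappa^5\sigma\leq\theta p .
\end{equation}

\subsection{Reduction to a homogeneous system}

Extend $a$ and $m$ componentwise to $\cH^2$, and write $\Re$ for the Hermitian part of a matrix. Consider forms
\[
\fb(U,W):=\int_\Omega\big(\fA\nabla U:\overline{\nabla W}-k^2\fR U\cdot\overline W\big)-\ri k\int_{\Gamma_N}\fZ U\cdot\overline W
\]
on $\cH^2$ whose coefficients lie in a fixed bounded set of piecewise-smooth functions and satisfy
\begin{equation}\label{eq:class}
\Re\fA=A\oplus A,\qquad\Re\fR\leq\kappa^4\rho,\qquad\fZ=\fZ^* .
\end{equation}

\begin{proposition}\label{prop:hom}
If $\fb(U,W)=0$ for all $W\in\cH^2$ and $\|U\|\leq1$, then $\|U-I_qU\|_{W^{1,\infty}(\Omega)}$ is negligible.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:approx} using Proposition \ref{prop:hom}]
The pair $U=(\phi_j,kz)$ solves the homogeneous problem with
\[
\fA=A\oplus(A\mp\ri A_1),\qquad\fR=\begin{pmatrix}k^{-2}\omega_j^2\rho&0\\k^{-1}\rho&\rho\pm\ri\rho_1\end{pmatrix},\qquad\fZ=0\oplus(\pm Z),
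\]
where the upper signs correspond to the first equation for $z$ and the lower signs to the second. Since $\Re\fR\leq(\kappa^2+k^{-1})\rho$, \eqref{eq:class} holds for large $k$. Since $\|U\|\leq Ck^{M+1}$, the assertion about $z$ follows. For the assertion about $\phi_j$, take $U=(\phi_j,0)$ and delete the off-diagonal entry of $\fR$.
\end{proof}

From now on $U$ is as in Proposition \ref{prop:hom}. Taking the real part of $\fb(U,U)=0$ gives $\|U\|_{H^1}\leq Ck$. Write $H^l$ for piecewise Sobolev norms. The standard regularity theory for coercive boundary and transmission problems (see, e.g., \cite[Chapter 4]{Mc}) gives $\|U\|_{H^{l+2}}\leq C_l(k^2\|U\|_{H^l}+k\|U\|_{H^{l+1}})$. Therefore
\begin{equation}\label{eq:reg}
\|U\|_{H^l}\leq C_lk^l\quad\text{for all }l\geq0 .
\end{equation}

\subsection{Localisation}\label{sec:loc}

Fix a block $B$ and a point $y^0\in[0,1]^d$. Let $x^0:=F_B(y^0)$, and translate the coordinates so that $y^0=0$. Extend $F_B$ to a smooth chart near $0$.

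If $x^0\in\Gamma$, then $x^0$ lies on exactly one $(d-1)$-dimensional face of $B$ contained in $\Gamma$, because $\Gamma$ is smooth and adjacent faces are transversal. After an isometry of the cube, this face lies in $\{y_d=0\}$ and $B$ lies in $\{y_d\geq0\}$. We can choose the extension so that $\Gamma=\{y_d=0\}$ locally. Indeed, in coordinates that flatten $\Gamma$, the last component of $F_B$ is $y_d$ times a nonvanishing smooth function, and we extend that function.

In this chart the forms keep their structure, and we keep the same letters for their coefficients. A subscript $0$ denotes freezing at $y=0$, separately on each side of an interface. Then $a_0,m_0,\cH_0$ are the pull-backs of $a_{x^0},m_{x^0},\cH_{x^0}$ by $DF_B(y^0)$. We call a direction $i$ \emph{tangential} if $x^0\notin\Gamma$ or $i<d$. For tangential $i$, Definition \ref{def:G} gives
\begin{equation}\label{eq:tang}
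m_0(\partial_iw,\partial_iw)\leq S^2a_0(w,w)\quad\text{for all }w\in\cH_0 .
\end{equation}

Let $r>0$ be small; it is chosen below independently of $N$. Take smooth functions $\chi,\psi:\R^d\to[0,1]$ such that
\begin{itemize}
\item $\chi=1$ on $\{|y|\leq2r\}$ and $\operatorname{supp}\chi\subset\{|y|<3r\}$, and
\item $\psi=0$ on $\{|y|\leq r\}$ and $\psi=1$ on $\{|y|\geq2r\}$.
\end{itemize}
Let
\[
V:=\chi e^{-\sqrt k\psi}U .
\]
Then $V=U$ for $|y|\leq r$, and $\|V\|_{H^l}\leq C_{l,r}k^l$. Every term containing a derivative of $\chi$ carries the factor $e^{-\sqrt k}$. Testing the equation for $U$ with $\chi e^{-\sqrt k\psi}W$ therefore gives, for all $W\in\cH_0^2$,
\begin{multline}\label{eq:V}
\int\Big(\fA(\nabla+\sqrt k\nabla\psi)V:\overline{(\nabla-\sqrt k\nabla\psi)W}-k^2\fR V\cdot\overline W\Big)\\-\ri k\int_{y_d=0}\fZ V\cdot\overline W=O(k^{-\infty})\|W\|_k ,
\end{multline}
where the boundary integral is present only if $x^0\in\Gamma_N$. Likewise, on each side of $\Gamma$ the corresponding differential equation holds up to a remainder that is $O(k^{-\infty})$ in every $H^l$.

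Because of the support of $V$, we may replace $\fA$ by $\fA_0+\chi(y/2)(\fA-\fA_0)$, and similarly for $\fR$ and $\fZ$. The left-hand side of \eqref{eq:V} is then $\fb_0(V,W)+\mathfrak e(V,W)$. Here $\mathfrak e$ is a finite sum of terms
\begin{equation}\label{eq:pert}
k^{2-|\gamma|-|\gamma'|}\int\mathfrak c\,\partial^\gamma V\cdot\overline{\partial^{\gamma'}W}\quad(|\gamma|,|\gamma'|\leq1)\qquad\text{and}\qquad k\int_{y_d=0}\mathfrak c\,V\cdot\overline W .
\end{equation}
Each $\mathfrak c$ is supported in $\{|y|\leq6r\}$, is piecewise smooth uniformly in $k$, and satisfies $|\mathfrak c|\leq Cr+C_rk^{-1/2}$.

\subsection{The tangential directions}

Let $D_i:=-\ri\partial_i$. For tangential $i$, let $\Lambda_i$ be the Fourier multiplier $1_{\{|D_i|\leq\kappa^4Sk\}}$.

\begin{lemma}\label{lem:band}
If $r$ is small enough, then $\|V-\Lambda_iV\|_{H^l}=O(k^{-\infty})$ for every $l$ and every tangential $i$.
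\end{lemma}

\begin{proof}
Fix $N$. Let $\varphi(\eta)$ equal $0$ for $|\eta|\leq\kappa^3Sk$, equal $N\log k$ for $|\eta|\geq\kappa^4Sk$, and be affine in $|\eta|$ in between. For large $k$ its Lipschitz constant is at most $k^{-1/2}$. Considering the cases $|\eta-\eta'|\leq k^{1/2}$ and $|\eta-\eta'|>k^{1/2}$ separately, we see that
\[
|e^{\varphi(\eta)-\varphi(\eta')}-1|\leq2k^{-1/2}(1+|\eta-\eta'|)^{2N+1}.
\]
The Fourier transform in $y_i$ of each coefficient $\mathfrak c$ in \eqref{eq:pert} decays rapidly. Thus, by Young's inequality,
\begin{equation}\label{eq:comm}
\|e^{\varphi(D_i)}\mathfrak c\,e^{-\varphi(D_i)}-\mathfrak c\|_{L^2\to L^2}\leq C_{N,r}k^{-1/2}.
\end{equation}

Let $Y:=e^{\varphi(D_i)}V$, and take $W:=e^{\varphi(D_i)}Y$ in \eqref{eq:V}. The multiplier preserves $\cH_0^2$ and commutes with derivatives, traces and the frozen coefficients. Hence $\fb_0(V,W)=\fb_0(Y,Y)$. By \eqref{eq:comm} and the trace inequality $k\|Y\|^2_{L^2(y_d=0)}\leq C\|Y\|_k^2$,
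\begin{equation}\label{eq:upper}
|\fb_0(Y,Y)|\leq(Cr+C_{N,r}k^{-1/2})\|Y\|_k^2+O(k^{-\infty})\|Y\|_k .
\end{equation}

Split $Y=Y^\flat+Y^\sharp$, where $Y^\flat:=1_{\{|D_i|\leq\kappa^3Sk\}}Y$. This splitting is orthogonal for both $a_0$ and $m_0$, and \eqref{eq:tang} gives $\kappa^6k^2m_0(Y^\sharp,Y^\sharp)\leq a_0(Y^\sharp,Y^\sharp)$. By \eqref{eq:class} and \eqref{eq:Kornx},
\[
\Re\fb_0(Y,Y)\geq a_0(Y,Y)-\kappa^4k^2m_0(Y,Y)\geq c\|Y\|_k^2-Ck^2\|Y^\flat\|^2 .
\]
Since $\varphi$ vanishes at the frequencies of $Y^\flat$, we have $\|Y^\flat\|\leq\|V\|\leq C$. Comparing with \eqref{eq:upper}, with $r$ small and then $k$ large, we obtain $\|Y\|\leq C$. Therefore $\|V-\Lambda_iV\|\leq Ck^{-N}$. As $N$ is arbitrary, interpolation with the bound $\|V-\Lambda_iV\|_{H^{2l}}\leq C_{l,r}k^{2l}$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:linet}
Let $K\subset B$ be an element contained in $\{|y|\leq r\}$, and let $i$ be tangential. On every line in $\hK$ parallel to the $t_i$-axis, the distance in the maximum norm from $U\circ F_K$ to $(\PP_q)^{2\nu}$ is negligible.
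\end{lemma}

\begin{proof}
By Lemma \ref{lem:band} and the Sobolev embedding, we may replace $U$ by $\Lambda_iV$. The $L^2$ norm of $V$ on each line parallel to the $y_i$-axis is at most $k^C$. By Fourier inversion, $\Lambda_iV$ on such a line is an entire function of $t_i$ bounded by $k^C\exp(\kappa^4\sigma|\Im t_i|)$. Choose $\tau>0$ with $\sinh\tau\leq\kappa^{1/2}\tau$. By (P4), the $n$th Chebyshev coefficient is at most $k^C\exp(\tau(\kappa^{9/2}\sigma-n))$. By \eqref{eq:sigma}, the sum of these bounds over $n>q$ is at most $k^Ce^{-c\sigma}$, which is negligible.
\end{proof}

\subsection{The normal direction}

\begin{lemma}\label{lem:linen}
If $x^0\in\Gamma$ and $r$ is small enough, then the conclusion of Lemma \ref{lem:linet} also holds for $i=d$.
\end{lemma}

\begin{proof}
We work in $\{y_d\geq0\}$, and write $\eta=(\eta',\eta_d)$ and $D'=(D_1,\dots,D_{d-1})$.

\paragraph{Step 1: an ordinary differential equation.}
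Let $\Lambda:=\Lambda_1\cdots\Lambda_{d-1}$ and $\cX:=\Lambda L^2(\R^{d-1};\C^{4\nu})$, and let
\[
X(y_d):=\big(\Lambda V,\,k^{-1}\partial_d\Lambda V\big)(\cdot,y_d)\in\cX .
\]
By \eqref{eq:Kornx} and \eqref{eq:class}, the matrix multiplying $-\partial_d^2V$ in the equation for $V$ has positive definite Hermitian part. We solve this equation for $\partial_d^2V$, replace $V$ by $\Lambda V$ using Lemma \ref{lem:band}, and apply $\Lambda$. Since $k^{-1}D'$ is uniformly bounded on $\cX$, the result is
\begin{equation}\label{eq:ODE}
\partial_dX=k\big(\cA+\cB(y_d)\big)X+O(k^{-\infty}),
\end{equation}
with the remainder measured in $\cX$, uniformly in $y_d$. Here $\cA=\cA(k^{-1}D')$, where $\cA(\eta')$ is the companion matrix of the frozen equation, and the operators $\cB(y_d)$ on $\cX$ satisfy
\begin{equation}\label{eq:B}
\|\cB\|\leq Cr+C_rk^{-1/2},\qquad\|\partial_d^l\cB\|\leq C_{l,r}.
\end{equation}

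Let $A_0(\eta)$ and $\fA_0(\eta)$ be the symbols of the frozen second-order terms. At interior points of $B$, Definition \ref{def:G} and Plancherel's theorem bound the slowness in the direction $y_d$. By continuity,
\[
\rho_0\eta_d^2\leq S^2A_0(\eta)\quad\text{for all }\eta\in\R^d .
\]
If $|\eta_d|\geq\kappa^3S$, then \eqref{eq:class} gives $\Re(\fA_0(\eta)-\fR_0)\geq(\kappa^6-\kappa^4)\rho_0>0$. Hence $\ri\eta_d$ is not an eigenvalue of $\cA(\eta')$. The frozen coefficients and $\eta'$ range over compact sets on which this holds, and so $\|(\ri\lambda+\cA)^{-1}\|\leq C/|\lambda|$ for real $\lambda$ with $|\lambda|\geq\kappa^3S$. Applying this with $\lambda/\sin\vartheta$ in place of $\lambda$ (the case $\sin\vartheta=0$ is trivial), we obtain
\begin{equation}\label{eq:resolvent}
\|(\ri\lambda+\sin\vartheta\,\cA)^{-1}\|\leq C\quad\text{for all real }\vartheta,\lambda\text{ with }|\lambda|\geq\kappa^3S .
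\end{equation}

\paragraph{Step 2: an elliptic estimate on the circle.}
Let $\mu:=kh/2=\sigma/S$, $D:=-\ri\partial_\vartheta$, and $\cL:=\mu^{-1}\partial_\vartheta+\sin\vartheta\,\cA$. We claim that, for large $\mu$ and all $z\in H^1(\R/2\pi\mathbb Z;\cX)$,
\begin{equation}\label{eq:circle}
\|z\|\leq C\|\cL z\|+C\|1_{\{|D|\leq\kappa^4\sigma\}}z\| .
\end{equation}
Take $\zeta\in C_c^\infty((-1,1);\R)$ with $\sum_{l\in\mathbb Z}\zeta(\cdot-l)^2=1$, and let $\zeta_l:=\zeta(\mu^{-1/2}D-l)$. At the frequencies $n$ of $\zeta_lz$ we have $|n/\mu-l\mu^{-1/2}|\leq\mu^{-1/2}$. If $|l|\mu^{-1/2}\geq\kappa^3S$, then \eqref{eq:resolvent} with $\lambda=l\mu^{-1/2}$ gives
\[
\|\zeta_lz\|\leq C\|\zeta_l\cL z\|+C\|[\sin\vartheta,\zeta_l]z\|+C\mu^{-1/2}\|\zeta_lz\| .
\]
Multiplication by $\sin\vartheta$ shifts frequencies by $\pm1$, and so $\sum_l\|[\sin\vartheta,\zeta_l]z\|^2\leq C\mu^{-1}\|z\|^2$. For the remaining $l$, the frequencies of $\zeta_lz$ are at most $\kappa^3\sigma+\mu^{1/2}\leq\kappa^4\sigma$ in modulus. Squaring and summing over $l$ proves \eqref{eq:circle}.

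\paragraph{Step 3: decay of the Chebyshev coefficients.}
Let $y_*$ be the $y_d$-coordinate of the centre of $K$, and let
\[
w(\vartheta):=X\big(y_*+\tfrac h2\cos\vartheta\big),\qquad\cB_K(\vartheta):=\cB\big(y_*+\tfrac h2\cos\vartheta\big).
\]
Then $\|w\|_{H^1}\leq k^C$, and \eqref{eq:ODE} becomes
\begin{equation}\label{eq:w}
\cL w=-\sin\vartheta\,\cB_Kw+O(k^{-\infty}).
\end{equation}
Fix an integer $N$. Let $\varphi(n)$ equal $0$ for $|n|\leq\kappa^4\sigma$, equal $N\log k$ for $|n|\geq\kappa^5\sigma$, and be affine in $|n|$ in between. Its slope is
\[
\tau:=\frac{N\log k}{(\kappa^5-\kappa^4)\sigma}\leq\frac{CN}{C_1},
\]
and we take $C_1$ so large that $\tau\leq1$. Conjugation by $e^{\varphi(D)}$ changes $\sin\vartheta$, and hence $\cL$, by at most $C\tau$ in norm.

Let $\widehat\cB(j)$ be the Fourier coefficients of $\cB_K$. By \eqref{eq:B} and (P3), $\|\widehat\cB(j)\|\leq C_{l,r}(h/|j|)^l$ for $|j|\geq l\geq1$. If $\tau|j|>1$, then $|j|/h>ck/(N\log k)\geq k^{1/2}$ for large $k$. Therefore
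\[
\min\{e^{\tau|j|},k^N\}\leq e+(|j|/h)^{2N}\quad\text{for all }j .
\]
We use $l=2N+2$ when $|j|\geq2N+2$, and $l=1$ together with $e^{\tau|j|}\leq e^{2N+2}$ for the other $j\neq0$. This gives
\[
\|e^{\varphi(D)}\cB_Ke^{-\varphi(D)}\|\leq\sum_{j\in\mathbb Z}\|\widehat\cB(j)\|\min\{e^{\tau|j|},k^N\}\leq Cr+C_rk^{-1/2}+C_{N,r}h .
\]
By \eqref{eq:w}, the function $z:=e^{\varphi(D)}w$ thus satisfies
\[
\|\cL z\|\leq\Big(Cr+C_rk^{-1/2}+C_{N,r}h+\frac{CN}{C_1}\Big)\|z\|+O(k^{-\infty}).
\]
Choose first $r$, and then $h_0$, $C_1$ and $k_0$, so that the first term is absorbed in \eqref{eq:circle}. Since $\varphi(n)=0$ for $|n|\leq\kappa^4\sigma$, we obtain $\|z\|\leq k^C$ with $C$ independent of $N$. By \eqref{eq:sigma},
\[
\|1_{\{|D|>q\}}w\|\leq k^{C-N}.
\]
Interpolating with $\|w\|_{H^1}\leq k^C$, we see that $1_{\{|D|>q\}}w$ is negligible in $L^\infty(\R/2\pi\mathbb Z;\cX)$. Members of $\cX$ satisfy $\|\cdot\|_{L^\infty}\leq Ck^{(d-1)/2}\|\cdot\|_{L^2}$, so it is also negligible pointwise.

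Finally, $w$ is even, and so $1_{\{|D|\leq q\}}w$ is a polynomial of degree at most $q$ in $t_d=\cos\vartheta$. Since $U-\Lambda V=O(k^{-\infty})$ on $K$, the lemma follows.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:hom}}

For each block, finitely many of the balls $\{|y-y^0|<r\}$ cover $[0,1]^d$. If $h_0$ is small, then each element lies in one of them. By Lemmas \ref{lem:linet} and \ref{lem:linen} and (P2), interpolating $U\circ F_K$ with degree $q$ in any one variable produces a negligible error in the maximum norm. Interpolating in one variable after another, and using (P2) again, we find that $\|U-I_qU\|_{L^\infty}$ is negligible.

By \eqref{eq:reg} and (P2), $\|(U-I_qU)\circ F_K\|_{C^2(\hK)}\leq k^C$. The inequality $\|g\|_{C^1}\leq C\|g\|_{C^0}^{1/2}\|g\|_{C^2}^{1/2}$ on $\hK$ and the bound $h^{-1}\leq Ck$ complete the proof. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

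Let $\gamma:=G_*/\pi<1$, so that $2p/(kh)\leq\gamma S$. In particular, $kh\to\infty$. Fix $\lambda>1$ with $\lambda^3\gamma<1$.

\paragraph{Step 1: a slow wave in the frozen medium.}
Choose $B$, $i$ and $y^0$ such that $s(F_B(y^0),\partial_iF_B(y^0))>S/\lambda$. In the chart of \S\ref{sec:loc}, the quotient in \eqref{eq:s} for a fixed $w$ is continuous as the base point moves (along $\Gamma$, if $F_B(y^0)\in\Gamma$). We may therefore assume that $y^0$ lies in $(0,1)^d$, or in the relative interior of a face contained in $\Gamma$.

Near $y^0$ we use the block coordinates. If the face lies in $\Gamma_I$, we continue them across it by those of the neighbouring block, so that the elements on both sides are cubes. The frozen forms $a_0,m_0$ in these coordinates are obtained from the physical ones by a continuous piecewise-linear change of variables, which takes translations in $y_i$ to translations along $\partial_iF_B(y^0)$. Hence there is $w\in\cH_0$ with
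\begin{equation}\label{eq:slowwave}
S^2a_0(w,w)<\lambda^2m_0(\partial_iw,\partial_iw).
\end{equation}

Decompose $w$ into pieces with $\lambda^n\leq|D_i|<\lambda^{n+1}$, $n\in\mathbb Z$. Both sides of \eqref{eq:slowwave} are additive, so one of the pieces satisfies it. The inequality is also invariant under dilations. We may thus assume that the frequencies of $w$ in the $i$th variable satisfy $\lambda\gamma S\leq|\eta_i|\leq\lambda^2\gamma S$, and that $m_0(w,w)=1$. Then $a_0(w,w)<\lambda^6\gamma^2$. Given $\epsilon>0$, choose $w^\epsilon\in\cH_0$ with bounded support such that
\[
\|w^\epsilon-w\|\leq\epsilon,\qquad m_0(w^\epsilon,w^\epsilon)=1,\qquad a_0(w^\epsilon,w^\epsilon)<\lambda^6\gamma^2 .
\]
Let $y^k\to y^0$ be centres of elements or, in the surface case, centres of element faces in $\Gamma$. Let $w_k(y):=k^{d/2}w^\epsilon(k(y-y^k))$. For large $k$ this defines a member of $\cH$, with
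\begin{equation}\label{eq:wk}
\|w_k\|_m\to1,\qquad k^{-2}a(w_k,w_k)\to a_0(w^\epsilon,w^\epsilon).
\end{equation}

\paragraph{Step 2: this wave is almost orthogonal to $V^p$.}
Let $v_k\in V^p$ with $\|v_k\|_m\leq1$. Along a subsequence, the functions $z\mapsto k^{-d/2}v_k(y^k+z/k)$ converge weakly on bounded sets to a function $v$ with $\|v\|\leq C$. A bounded set of $z$ eventually corresponds to points of the one or two elements containing $y^k$, and on it $t_i=2z_i/(kh)\to0$. Thus (P5) gives, for each fixed $n$,
\[
\|\partial_i^nv\|\leq C\limsup\Big(\frac{2(p+n)}{kh}\Big)^n\leq C(\gamma S)^n,
\]
with $C$ independent of $n$. Hence the frequencies of $v$ in the $i$th variable satisfy $|\eta_i|\leq\gamma S$, and so $m_0(v,w)=0$. Therefore $m(v_k,w_k)\to m_0(v,w^\epsilon-w)$ along the subsequence. We conclude that
\begin{equation}\label{eq:orth}
\limsup\ \max\{|m(v,w_k)|:v\in V^p,\ \|v\|_m\leq1\}\leq C\epsilon .
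\end{equation}

\paragraph{Step 3: projection onto $\cM_k$.}
Let $u$ be the $m$-orthogonal projection of $w_k$ onto $\cM_k$. Since $\|w_k-u\|_m^2\leq k^{-2}a(w_k,w_k)$, \eqref{eq:wk} gives $\liminf\|u\|_m^2\geq1-\lambda^6\gamma^2$. Let $v$ be the best approximation to $u$ from $V^p$ in $\|\cdot\|_m$, so that $\|v\|_m\leq\|u\|_m$. By \eqref{eq:orth},
\[
\|u-v\|_m\|w_k\|_m\geq|m(u-v,w_k)|\geq\|u\|_m^2-(C\epsilon+o(1))\|u\|_m .
\]
The lower limit in Theorem \ref{thm:sharp} is therefore at least $\sqrt{1-\lambda^6\gamma^2}-C\epsilon$. Now let $\epsilon\to0$ and $\lambda\to1$. \qed

\appendix

\section{Standard facts about polynomials}\label{app:poly}

Our references for the following are \cite{CHQZ,Tr}.

\begin{itemize}
\item[(P1)] The GLL rule with $p+1$ nodes has positive weights and is exact on $\PP_{2p-1}$. The polynomials $L_0,\dots,L_p$ are orthogonal for $(\cdot,\cdot)_p$. Moreover $(L_n,L_n)_p=\|L_n\|^2=2/(2n+1)$ for $n<p$, and $(L_p,L_p)_p=2/p$. Hence $\|u\|^2\leq(u,u)_p\leq3^d\|u\|^2$ on $\QQ_p$.

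\item[(P2)] On $\QQ_n$, $\|\nabla u\|\leq Cn^2\|u\|$, both in $L^2(\hK)$ and in $L^\infty(\hK)$. The norm of GLL interpolation of degree $n$ on $C(\hK)$ is at most $Cn^C$.

\item[(P3)] Suppose that $|\partial^\gamma g|\leq C_\gamma h^{|\gamma|}$ on $\hK$ for all $\gamma$, with $h\leq1$. Then, for $n\geq l\geq1$, $g$ is within $C_l(h/n)^l$ of $\QQ_n$ in the maximum norm (Jackson's theorem). In one variable, the $n$th Chebyshev coefficient of $g$ obeys the same bound, also when $g$ takes values in a Banach space. To see the latter, subtract the Taylor polynomial of degree $l-1$, substitute $t=\cos\vartheta$, and integrate by parts $l$ times.

\item[(P4)] If $g$ is entire, then for every $\tau>0$ its $n$th Chebyshev coefficient is at most $2e^{-n\tau}$ times the maximum of $|g|$ on the ellipse $\{\cos(\vartheta+\ri\tau):\vartheta\in\R\}$. On this ellipse $|\Im t|\leq\sinh\tau$.

\item[(P5)] For $u\in\PP_p$, $\int_{-1}^1(1-t^2)^n|u^{(n)}|^2\,dt\leq(p+n)^{2n}\|u\|^2$. Indeed, the $L_l^{(n)}$, $l\geq n$, are orthogonal for the weight $(1-t^2)^n$, with squared norms $\frac{(l+n)!}{(l-n)!}\|L_l\|^2$.
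\end{itemize}

\section{Proof of Lemma \ref{lem:most}}\label{app:most}

There are $O(k_*^d)$ eigenfrequencies below $3k_*$. Hence the set of $k\in[k_*,2k_*]$ with $\min_j|k^2-\omega_j^2|<k^{-d}$ has measure $O(1/k_*)$. Summing dyadically, the set of all such $k\geq k_0$ has measure $O(1/k_0)$.

Let $k$ lie outside this set, let $u$ satisfy \eqref{eq:harm}, and let $\|f\|_*$ be the norm of $f$ dual to $\|\cdot\|_k$. Taking imaginary parts gives $\ell(u,u)\leq\|f\|_*\|u\|_k$. Since $\ell$ is nonnegative, $|\ell(u,v)|\leq C\ell(u,u)^{1/2}\|v\|_k$. Expanding in modes in the equation $a(u,v)-k^2m(u,v)=\langle f,v\rangle+\ri\ell(u,v)$, we obtain
\[
\|u\|_k\leq Ck^{d+2}\big(\|f\|_*+\|f\|_*^{1/2}\|u\|_k^{1/2}\big).
\]
Therefore $\|u\|_k\leq Ck^{2d+4}\|f\|_*$. \qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Ai} M.~Ainsworth. Discrete dispersion relation for $hp$-version finite element approximation at high wave number. \emph{SIAM J. Numer. Anal.}, 42:553--575, 2004.

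\bibitem{AW} M.~Ainsworth and H.~A.~Wajid. Dispersive and dissipative behavior of the spectral element method. \emph{SIAM J. Numer. Anal.}, 47:3910--3937, 2009.

\bibitem{Be} M.~Bernkopf. \emph{Finite element analysis of the heterogeneous Helmholtz equation and least squares methods}. PhD thesis, TU Wien, 2021.

\bibitem{BCM} M.~Bernkopf, T.~Chaumont-Frelet, and J.~M.~Melenk. Wavenumber-explicit stability and convergence analysis of $hp$ finite element discretizations of Helmholtz problems in piecewise smooth media. \emph{Math. Comp.}, 94, 2025; arXiv:2209.03601.

\bibitem{CHQZ} C.~Canuto, M.~Y.~Hussaini, A.~Quarteroni, and T.~A.~Zang. \emph{Spectral Methods: Fundamentals in Single Domains}. Springer, 2006.

\bibitem{CN} T.~Chaumont-Frelet and S.~Nicaise. Wavenumber explicit convergence analysis for finite element discretizations of general wave propagation problems. \emph{IMA J. Numer. Anal.}, 40:1503--1543, 2020.

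\bibitem{CS} T.~Chaumont-Frelet and E.~A.~Spence. The geometric error is less than the pollution error when solving the high-frequency Helmholtz equation with high-order FEM on curved domains. arXiv:2401.16413, 2024.

\bibitem{CT} J.~M.~Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.}, 34:251--270, 1973.

\bibitem{DS} J.~D.~De~Basabe and M.~K.~Sen. Grid dispersion and stability criteria of some common finite-element methods for acoustic and elastic wave equations. \emph{Geophysics}, 72:T81--T95, 2007.

\bibitem{GLSW1} J.~Galkowski, D.~Lafontaine, E.~A.~Spence, and J.~Wunsch. Decompositions of high-frequency Helmholtz solutions via functional calculus, and application to the finite element method. \emph{SIAM J. Math. Anal.}, 55:3903--3958, 2023.

\bibitem{GLSW2} J.~Galkowski, D.~Lafontaine, E.~A.~Spence, and J.~Wunsch. The $hp$-FEM applied to the Helmholtz equation with PML truncation does not suffer from the pollution effect. \emph{Commun. Math. Sci.}, 22, 2024; arXiv:2207.05542.

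\bibitem{GMS} J.~Galkowski, M.~Meliani, and E.~A.~Spence. The $hp$-FEM does not suffer from the pollution effect for piecewise-smooth Helmholtz problems with Gevrey regularity at boundaries. arXiv:2607.16073, 2026.

\bibitem{GS} J.~Galkowski and E.~A.~Spence. Sharp preasymptotic error bounds for the Helmholtz $h$-FEM. \emph{SIAM J. Numer. Anal.}, 63, 2025.

\bibitem{GO} D.~Gottlieb and S.~A.~Orszag. \emph{Numerical Analysis of Spectral Methods: Theory and Applications}. SIAM, 1977.

\bibitem{KV} D.~Komatitsch and J.-P.~Vilotte. The spectral element method: an efficient tool to simulate the seismic response of 2D and 3D geological structures. \emph{Bull. Seismol. Soc. Am.}, 88:368--392, 1998.

\bibitem{LSW1} D.~Lafontaine, E.~A.~Spence, and J.~Wunsch. For most frequencies, strong trapping has a weak effect in frequency-domain scattering. \emph{Comm. Pure Appl. Math.}, 74:2025--2063, 2021.

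\bibitem{LSW3} D.~Lafontaine, E.~A.~Spence, and J.~Wunsch. Wavenumber-explicit convergence of the $hp$-FEM for the full-space heterogeneous Helmholtz equation with smooth coefficients. \emph{Comput. Math. Appl.}, 113:59--69, 2022.

\bibitem{LAZ} H.~Li, D.~Appel\"o, and X.~Zhang. Accuracy of spectral element method for wave, parabolic and Schr\"odinger equations. \emph{SIAM J. Numer. Anal.}, 60, 2022; arXiv:2103.00400.

\bibitem{Mc} W.~McLean. \emph{Strongly Elliptic Systems and Boundary Integral Equations}. Cambridge University Press, 2000.

\bibitem{MS1} J.~M.~Melenk and S.~Sauter. Convergence analysis for finite element discretizations of the Helmholtz equation with Dirichlet-to-Neumann boundary conditions. \emph{Math. Comp.}, 79:1871--1914, 2010.

\bibitem{MS2} J.~M.~Melenk and S.~Sauter. Wavenumber explicit convergence analysis for Galerkin discretizations of the Helmholtz equation. \emph{SIAM J. Numer. Anal.}, 49:1210--1243, 2011.

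\bibitem{OS} S.~P.~Oliveira and G.~Seriani. Effect of element distortion on the numerical dispersion of spectral element methods. \emph{Commun. Comput. Phys.}, 9:937--958, 2011.

\bibitem{Pa} A.~T.~Patera. A spectral element method for fluid dynamics: laminar flow in a channel expansion. \emph{J. Comput. Phys.}, 54:468--488, 1984.

\bibitem{Sc} A.~H.~Schatz. An observation concerning Ritz--Galerkin methods with indefinite bilinear forms. \emph{Math. Comp.}, 28:959--962, 1974.

\bibitem{Tr} L.~N.~Trefethen. \emph{Approximation Theory and Approximation Practice}. SIAM, 2013.

\bibitem{WT} J.~A.~C.~Weideman and L.~N.~Trefethen. The eigenvalues of second-order spectral differentiation matrices. \emph{SIAM J. Numer. Anal.}, 25:1279--1298, 1988.

\bibitem{Zh} Z.~Zhang. How many numerical eigenvalues can we trust? \emph{J. Sci. Comput.}, 65:455--466, 2015.

\end{thebibliography}
}

\end{document}
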